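\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lmargin=55pt,rmargin=55pt,tmargin=60pt,bmargin=65pt]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ball}{\mathbb{B}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title{\bf Large orders and vacuum decay in the melonic expansion\\ of irreducible random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule\bigskip
\begin{abstract}
\noindent We determine the scale of the non-perturbative effects in the $1/N$ expansion of irreducible $\mathrm{O}(N)$ tensors with simplex interaction, in every rank $r\geq3$. Up to exponential factors, the coefficient of $N^{-\omega}$ is at most $\omega^{2\omega/r}$ at every subcritical coupling. This rate is attained outside a set of couplings of zero capacity, so the expansion diverges. When optimally truncated, it describes with accuracy $\exp(-cN^{r/2})$ the state reached by the Langevin dynamics of the model. The lifetime of this state lies between $\exp(cN^{r/2})$ and $\exp(CN^{r/2})$. In rank $5$, this gives a sharp quantitative form to the formal expansion of Carrozza and Harribey.
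\end{abstract}
\hrule\bigskip

\tableofcontents

\section{Introduction}

Melon diagrams govern the large $N$ limit of many random tensor models, starting with the colored ones \cite{G11,BGRR} and the $\mathrm{O}(N)^3$ model \cite{CT}. Klebanov and Tarnopolsky proposed that the same is true of a single symmetric traceless tensor \cite{KT}. This was proved for all irreducible tensors of rank $3$ in \cite{BCGK,C18}, and conjectured for higher ranks in \cite{C18}. Carrozza and Harribey then treated rank $5$ \cite{CH}. A model with two symmetric tensors had earlier been solved in any rank by Gurau \cite{G18}.

These are theorems on formal power series. They do not say how fast the terms of the $1/N$ expansion grow, or how accurately the expansion can describe an actual random tensor. Control of remainders uniformly in $N$ is available for positive quartic interactions of complex tensors \cite{G14,DGR}, and Borel--Le Roy summability without the right scaling in $N$ for some interactions of higher order \cite{LR}. A recent account is given in \cite{Smith}, where the tetrahedral model is still handled order by order. A basic obstacle is that the simplex action is unbounded below. Experience with matrix models suggests that its perturbative vacuum should decay, at a rate tied to the divergence of the $1/N$ expansion \cite{Marino}.

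We prove such a statement. Although the free energy is of order $N^r$, the divergence and the decay are both governed by the much smaller scale $N^{r/2}$.

\subsection{Outline of the results}

Theorem~\ref{thm:large} gives the growth of the coefficients. Theorem~\ref{thm:vacuum} bounds the remainders and determines the order of the logarithm of the lifetime. The proofs have three parts.

\paragraph{Counting graphs.} We remove two-point subgraphs by Schur's lemma, in the spirit of \cite{BCGK,CH}, and contract ladders, as Gurau and Schaeffer do for colored graphs \cite{GS}. The central estimate is that about $\omega^{2\omega/r}$ reduced graphs, at most, have degree $\omega$. To prove it we evaluate a graph one vertex at a time, and show that every non-local choice made in building it costs a factor $N^{-r/2}$. The observation that local choices are only exponentially many goes back to \cite{DJ,BZ}. The bound of a network by a product of operator norms is related to \cite{MS}.

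\paragraph{Large orders.} The count controls the perturbation series up to order $|N|^{r/2}$, also for complex $N$. Cauchy's estimate then bounds the coefficients. A better bound would contradict the growth of the Gaussian moments of the interaction.

\paragraph{The vacuum.} The tree expansion of stochastic quantization \cite{PW}, stopped at an order proportional to $N^{r/2}$, solves the Langevin equation up to an exponentially small force. Girsanov's theorem removes that force. (Stochastic quantization has been applied to stable quartic tensor field theories in \cite{CF}.) Conversely, the system can escape by growing a spike of norm of order $N^{r/4}$ on finitely many indices.

\paragraph{Plan of the paper.} Section~\ref{sec:model} contains the definitions and the two theorems. Sections~\ref{sec:pert} and~\ref{sec:local} set up the Feynman expansion and the local estimates, and Section~\ref{sec:count} counts graphs. The theorems are proved in Sections~\ref{sec:large} and~\ref{sec:vacuum}. Section~\ref{sec:outlook} lists what remains open.

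\section{The models and the main results}\label{sec:model}

Fix $r\geq3$ and put $q=r+1$. Let $\mathbf e$ be a primitive self-adjoint idempotent of $\mathbb R[\mathcal S_r]$, let $\Pi$ be the orthogonal projector onto the traceless tensors in $(\mathbb R^N)^{\otimes r}$, and set $\bP=\Pi\mathbf e$. We use the following classical facts, valid for large $N$ \cite{Weyl,BGH}. The image $\cV$ of $\bP$ is a non-trivial, absolutely irreducible representation of $\mathrm O(N)$, and all irreducible representations of rank $r$ arise in this way. The dimension $n$ of $\cV$ is a polynomial of degree $r$ in $N$. The operator $\Pi-1$ is a combination of products of Kronecker deltas that involve a trace, with coefficients rational in $N$.

Let $I(T)$ be any real linear combination, independent of $N$, of the contractions of $q$ copies of $T$ in which each two copies share exactly one index. We assume only that $I$ does not vanish identically on $\cV$ for some $N$. The spaces $\cV$ increase with $N$, so it then does not vanish for any larger $N$. The action is
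\begin{equation}
S(T)=\tfrac12|T|^2-\lambda H(T),\qquad H(T)=N^{-r(r-1)/4}I(T)=\frac1{q!}W(T,\dots,T),
\end{equation}
where $W\in\cV^{\otimes q}$ is symmetric. Let $Z$ be the expectation of $e^{\lambda H}$ under the standard Gaussian measure on $\cV$, viewed as a formal series in $\lambda$, and let
\begin{equation}
F(\lambda)=qN^{-r}\lambda\,\partial_\lambda\ln Z=qN^{-r}\lambda\langle H\rangle .
\end{equation}
For $r=5$, with $I$ equal to one sixth of the $5$-simplex contraction, this is the series $F_{\bP}$ of \cite{CH}.

We will see that $m=\lim_N\|W\|^2/(r!\,n)$ is finite and positive. Define the melonic series $G(\lambda)$ and its radius of convergence $\lambda_c$ by
\begin{equation}\label{eq:G}
G=1+m\lambda^2G^q,\qquad \lambda_c^2=\frac{r^r}{m\,q^q}.
\end{equation}
For real $|\lambda|<\lambda_c$ one has $1\leq G<q/r$. For real $|\lambda|>\lambda_c$ the equation has no positive solution.

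For real $\lambda$, the Langevin dynamics on $\cV$ is
\begin{equation}\label{eq:langevin}
dT_t=-\nabla S(T_t)\,dt+\sqrt2\,dB_t,\qquad T_0=0 .
\end{equation}
It involves no cutoff and no stabilizing term. We write $\tau$ for its exit time from the ball $\ball=\{|T|^2<2n\}$.

\subsection{Main theorems}

\begin{theorem}\label{thm:large}
We have $F=\sum_{\omega\in\frac12\mathbb N}N^{-\omega}F^{(\omega)}$ as formal series. Every $F^{(\omega)}$ is holomorphic in the disc $|\lambda|<\lambda_c$, and $F^{(0)}=(G-1)\lim_N nN^{-r}$. On each compact subset of the disc,
\begin{equation}\label{eq:gevrey}
|F^{(\omega)}(\lambda)|\leq C^{1+\omega}\,\omega^{2\omega/r}.
\end{equation}
For all $\lambda$ in the disc outside a set of zero logarithmic capacity, and in particular for almost every real one,
\begin{equation}\label{eq:diverge}
\limsup_{\omega\to\infty}\ \omega^{-2/r}\,|F^{(\omega)}(\lambda)|^{1/\omega}>0 .
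\end{equation}
\end{theorem}
\begin{proof}
Combine Propositions~\ref{prop:gevrey} and~\ref{prop:diverge}.
\end{proof}

\begin{theorem}\label{thm:vacuum}
Let $\lambda$ be real, with $0<|\lambda|<\lambda_c$. There are constants $c,C>0$ and, for all large $N$, an $\mathrm O(N)$-invariant open set $\Omega\subset\ball$, such that the probability measure $\mu\propto\mathbf 1_\Omega\,e^{-S}dT$ has the following properties.
\begin{enumerate}
\item[(i)] If $N^{r/2}\leq t\leq e^{cN^{r/2}}$, then
\[
\Prob(\tau\leq t)+\|\mathrm{Law}(T_{t\wedge\tau})-\mu\|_{\mathrm{TV}}\leq e^{-cN^{r/2}} .
\]
\item[(ii)] For every $\omega_0\in\frac12\mathbb N$, which may depend on $N$,
\[
\Big|\,qN^{-r}\lambda\,\E_\mu H-\sum_{\omega<\omega_0}N^{-\omega}F^{(\omega)}(\lambda)\Big|\leq C^{1+\omega_0}\,\omega_0^{2\omega_0/r}N^{-\omega_0}.
\]
\item[(iii)] As $N\to\infty$, $\Prob(\tau>t,\ T_t\in\Omega)\to0$ uniformly in $t\geq e^{CN^{r/2}}$.
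\end{enumerate}
\end{theorem}
\begin{proof}
The three parts are Propositions~\ref{prop:state}, \ref{prop:moments} and~\ref{prop:decay}.
\end{proof}

By (i), the dynamics determines $\mu$ up to an exponentially small error. Taking for $\omega_0$ a small multiple of $N^{r/2}$ makes the error in (ii) exponentially small in $N^{r/2}$ as well. In rank $5$ only integer $\omega$ occur, the coefficients grow like $(\omega!)^{2/5}$, and the lifetime is $\exp(\Theta(N^{5/2}))$.

From now on $x=N^{-1/2}$. Constants $c,C$ may change from line to line. They may depend on the model, on the couplings and on the number of external legs, but not on $N$ or on the graph. In Sections~\ref{sec:pert}--\ref{sec:count}, $O(\cdot)$ refers to $N\to\infty$ for a fixed graph.

\section{Perturbative expansion}\label{sec:pert}

\subsection{Feynman graphs and skeletons}

A Feynman graph $\cG$ has $V$ vertices of valence $q$ and $j$ labeled legs. Loops and multiple edges are allowed, and automorphisms act on half-edges. Placing $W$ on the vertices and $\bP$ on the edges gives an invariant tensor $\cA(\cG)\in\cV^{\otimes j}$. We have
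\begin{equation}\label{eq:feynman}
\langle T^{\otimes j}\rangle=\sum_{\cG}\frac{\lambda^V}{|\Aut\cG|}\,\cA(\cG),
\end{equation}
where the graphs have no vacuum component.

By Schur's lemma, graphs with a one-point subgraph vanish, and a two-point graph has $\cA(\cG)=f(\cG)\bP$ for a scalar $f(\cG)$. Write $\langle T\otimes T\rangle=g\bP$. Integration by parts gives $\langle|T|^2\rangle-q\lambda\langle H\rangle=n$, that is,
\begin{equation}\label{eq:Fg}
F=nN^{-r}(g-1).
\end{equation}

We discard graphs whose amplitude vanishes identically. The \emph{degree} $\omega(\cG)\in\frac12\mathbb Z$ of a connected graph with $j\geq2$ legs is defined by $\|\cA(\cG)\|\asymp\sqrt n\,N^{-\omega(\cG)}$, where $\|\cdot\|$ is the Euclidean norm.

\begin{definition}
A connected graph with $V\geq1$ and $j\geq2$ is a \emph{skeleton} if at least three edges or legs leave every non-empty set of vertices, the full set being exempt when $j=2$. The \emph{melon} is the two-point skeleton with two vertices joined by $r$ edges.
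\end{definition}

We use the usual skeleton expansion \cite{CJT}. A connected graph with $j\geq3$ legs and no one-point subgraph comes from a unique skeleton, by insertion of two-point graphs on its $(qV+j)/2$ edges and legs. For a non-trivial two-point graph the same holds, with insertions on the $qV/2-1$ internal edges and on the second leg. Amplitudes and symmetry factors are compatible with these insertions.

\subsection{Strands and norms}

An invariant tensor with $j$ legs is a combination of tensors $\delta_\pi$, where $\pi$ pairs the $rj$ indices \cite{Weyl}. We call the pairs of $\pi$ \emph{corners}, and a corner with both ends on one leg a \emph{U-turn}. When such tensors are contracted, each closed strand, or \emph{face}, gives a factor $N$.

For a set $A$ of legs, $\cut_\pi(A)$ is the number of corners with exactly one end in $A$. We write $\|X\|_A$ for the norm of $X$ as an operator from the legs in $A$ to the others, so that $\|X\|_\emptyset=\|X\|$. We call $A$ a \emph{channel} if it is neither empty nor the set of all legs. Clearly
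\begin{equation}\label{eq:deltanorm}
\|\delta_\pi\|_A=N^{rj/4-\cut_\pi(A)/2}.
\end{equation}

\begin{lemma}\label{lem:coef}
If $X=\sum c_\pi\delta_\pi$, then $\|X\|_A\asymp\max_\pi|c_\pi|\,\|\delta_\pi\|_A$ for large $N$, with constants depending only on $rj$.
\end{lemma}
\begin{proof}
The upper bound is the triangle inequality. For the lower bound, fix $\pi$ and give its corners disjoint sets of $M\asymp N$ index values. Build an input and an output test vector as follows. A corner with both ends on the same side contributes $\sum e_i\otimes e_i$, summed over its set. A crossing corner contributes one fixed $e_i$ from its set to both sides. Every $\delta_{\pi'}$ with $\pi'\neq\pi$ vanishes on these vectors. After normalization, $\delta_\pi$ gives $M^{rj/4-\cut_\pi(A)/2}$.
\end{proof}

We record three facts, in which $X\in\cV^{\otimes j}$ is invariant.
\begin{itemize}
\item[(N1)] If $A$ is a single leg, then $\|X\|_A=\|X\|/\sqrt n$. This is Schur's lemma for $X^*X$.
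\item[(N2)] We have $X=\sum c_\pi\bP^{\otimes j}\delta_\pi$ with the sum restricted to pairings without U-turns, since $\bP$ kills the others. If $\|X\|=O(\sqrt n)$, then $c_\pi=O(N^{-r(j-2)/4})$.
\item[(N3)] A term of $\bP$ with $b$ U-turns at each end has coefficient $O(N^{-b})$, by Lemma~\ref{lem:coef}. It becomes a permutation of the strands, or \emph{unbroken edge}, after $b$ reconnections of two strands. Each reconnection changes the number of faces by at most one. Broken edges thus never give a higher power of $N$ than unbroken ones, as in \cite[Remark~1]{CH}.
\end{itemize}

The symmetrized kernel of $I$, multiplied by $\mathbf e^{\otimes q}$, is a fixed non-zero combination of pairings without U-turns. Applying $\Pi^{\otimes q}$ does not change their coefficients. Lemma~\ref{lem:coef} therefore gives $\|W\|^2\asymp n$, and $0<m<\infty$.

Consider a loopless network of tensors with an acyclic orientation, for instance the one defined by an ordering of its vertices. Its value is a product of operators, one for each vertex. Hence
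\begin{equation}\label{eq:product}
\text{norm of the network}\ \leq\ \prod_u\|X_u\|_{\mathrm{in}(u)},
\end{equation}
where $\mathrm{in}(u)$ is the set of incoming legs of $u$. Call an ordering \emph{bipolar} if every vertex but the first and the last has both an earlier and a later neighbor. By \cite{LEC}, a connected graph without cut vertex has a bipolar ordering with any two prescribed vertices as first and last.

\begin{lemma}\label{lem:order}
Consider a connected graph without cut vertex, and a vertex $o$. Let $D_1,\dots,D_p$ be disjoint connected sets of vertices that avoid $o$ and have connected complements. Then there is a bipolar ordering starting at $o$ in which every $D_i$ is an interval.
\end{lemma}
\begin{proof}
Contracting the $D_i$ creates no cut vertex, so the quotient has a bipolar ordering starting at $o$. To order $D_i$, merge all earlier vertices into one vertex and all later vertices into another, and join these two by an edge. The result has no cut vertex, and we apply \cite{LEC} again. If $D_i$ comes last, only the earlier vertices are merged.
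\end{proof}

\section{Dressed vertices and ladders}\label{sec:local}

Let $\pi$ be a pairing without U-turns. A \emph{family} $\cF=\{A_1,\dots,A_h\}$ consists of $h\geq0$ disjoint sets of at least two legs each. With $A=\bigcup A_i$, put
\begin{equation}
\Delta_\pi(\cF)=\frac{rh}2-\frac14\cut_\pi(A)-\frac14\sum_i\cut_\pi(A_i).
\end{equation}

\begin{lemma}\label{lem:faces}
Contract any number of pairs of indices of $\delta_\pi$, each pair lying within one $A_i$. The number of faces created is at most $\Delta_\pi(\cF)+\frac r2\sum_i(|A_i|-1)$.
\end{lemma}
\begin{proof}
There are $e(A)=(r|A|-\cut_\pi(A))/2$ corners inside $A$. A face uses at least two of them, unless it uses a single corner inside some $A_i$. So there are at most $\frac12(e(A)+\sum_ie(A_i))$ faces, which is the stated number.
\end{proof}

Let $\Delta^*_\pi\geq0$ be the maximum of $\Delta_\pi(\cF)$ over all families, where $r/2$ is first subtracted if $\cF$ covers all the legs.

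\begin{definition}
An invariant tensor with $j$ legs is \emph{tame} if it has an expansion as in (N2) with $c_\pi=O(N^{-r(j-2)/4-\Delta^*_\pi})$. It is \emph{bounded} in a channel if its norm there is $O(1)$, and \emph{small} if that norm is $O(N^{-1/2})$.
\end{definition}

\subsection{Dressed vertices}

\begin{lemma}\label{lem:vertex}
Contract $J\geq0$ legs of $W$ completely with invariant tensors $X_i\in\cV^{\otimes j_i}$, where $j_i\geq2$ and $\|X_i\|=O(\sqrt n)$. Suppose that $d=q-J\geq2$ legs remain. The resulting tensor is tame. It is small in every channel, except when $J=0$ and one side of the channel is a single leg, in which case it is bounded.
\end{lemma}
\begin{proof}
Expand $W$ in simplex contractions, and the $X_i$ by (N2). In a simplex contraction a set of $a$ legs has cut $a(q-a)$. By Lemma~\ref{lem:faces}, each term is $\bP^{\otimes d}\delta_\pi$ times $O(N^{-r(d-2)/4+\Delta})$, where
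\[
\Delta=\sum_i\Big(\frac r2-\frac{j_i(q-j_i)}4\Big)-\frac{dJ}4\leq-\frac{(d-1)J}4 .
\]
Here we used that there are at most $J/2$ brackets, each at most $1/2$. We drop the $\pi$ with U-turns. Any two remaining legs still share a corner, so $\cut_\pi(A)\geq|A|(d-|A|)$. Note also that $r=J+d-1$.

By \eqref{eq:deltanorm}, the exponent of $N$ in the channel $A$ is at most $\frac12(r-\cut_\pi(A))-\frac14(d-1)J$. If one side is a single leg, the cut equals $r$, and the claim follows since $J=0$ or $J\geq2$. Otherwise $d\geq4$ and the cut is at least $2(d-2)$. The exponent is then at most $(J-1)/2-3J/4\leq-1/2$.

For tameness we show that $\Delta^*_\pi\leq(d-1)J/4$. If $h=1$ and $A$ contains all legs, then $\Delta_\pi=r/2$. If $h=1$ and $A$ is proper, then $d\geq3$ and $\Delta_\pi\leq J/2$. If $h\geq2$, each $A_i$ has cut at least $2(d-2)$, so that, with $a=|A|\geq 2h$,
\[
\Delta_\pi(\cF)\leq\frac{a(J+1)}4-\frac{a(d-a)}4 .
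\]
For $a<d$ this is at most $(d-1)J/4$. For $a=d$ it equals $(d-1)J/4+q/4$, and $q/4\leq r/2$.
\end{proof}

\subsection{Ladders}

A \emph{rung} consists of two vertices joined by exactly $q-2$ edges. Taking one of the other two legs of each vertex as input, it defines an operator $L$ on $\cV\otimes\cV$. By \eqref{eq:product} and (N1),
\begin{equation}\label{eq:rung}
\|L\|_{\mathrm{op}}\leq\|W\|^2/n=r!\,m+o(1).
\end{equation}
The \emph{ladder} with $\ell\geq1$ rungs is the four-leg tensor $L^\ell$. Its input pair and its output pair are its \emph{ends}. For $\ell=1$, any two legs on different vertices count as an end.

\begin{lemma}\label{lem:ladder}
A ladder is tame and bounded in every channel. It is small in every channel that is not an end.
\end{lemma}
\begin{proof}
For ends use \eqref{eq:rung}. In any other channel of a single rung, the $q-2$ edges can be given a common direction so that both vertices have inputs and outputs, and one has at least two of each. Lemma~\ref{lem:vertex} then gives smallness. For $\ell\geq2$, such a channel separates the two legs of some end. Orient all edges between rungs in one direction, chosen so that the rung at the opposite end has an input and an output. The rung at the separated end has a single leg on one side, so it is small.

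By Lemma~\ref{lem:coef}, boundedness gives $c_\pi=O(N^{-r/2-(r-\cut_\pi(A))/2})$ for each channel $A$. A non-empty family on four legs is one proper set $A$, or two complementary pairs $A,A^c$, or the set of all legs. The first two contribute $(r-\cut_\pi(A))/2$ to the maximum defining $\Delta^*_\pi$. The last one and the empty family contribute $0$, which is covered by a single-leg channel.
\end{proof}

The next lemma extracts a small factor from any cycle.

\begin{lemma}\label{lem:pair}
Let $D$ be an interval in an ordered network, and suppose that $D$ contains a cycle. Assume that every vertex of $D$ is a copy of $W$ or a ladder, without loops, and has inputs and outputs. Assume that two copies of $W$ in $D$ share at most $q-3$ edges, and that no two ladders are joined end to end. Then $D$ contains two adjacent vertices that can be merged, keeping the orientation acyclic, into a tensor that is small in its channel.
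\end{lemma}
\begin{proof}
The cycle contains a directed path from a vertex $\alpha$ with at least two outputs to a vertex $\beta$ with at least two inputs. Among all pairs in $D$ related in this way, take one that is closest in the ordering. An interior vertex of a directed path from $\alpha$ to $\beta$ would have two inputs or two outputs, and would give a closer pair. So all such paths are single edges, and merging $\alpha$ with $\beta$ preserves acyclicity. Let $\nu\geq1$ be the number of these edges.

We are done if $\alpha$ or $\beta$ is small. Otherwise $\alpha$ is a copy of $W$ with one input or a ladder whose outputs form an end, and symmetrically for $\beta$. To bound the merged tensor we may reverse the $\nu$ edges.

If both are copies of $W$, the reversal leaves $\alpha$ with $\nu+1\geq2$ inputs and $q-1-\nu\geq2$ outputs, and symmetrically for $\beta$. Both become small.

Otherwise we may assume by symmetry that $\alpha$ is a ladder. If $\nu=1$, the reversal leaves $\alpha$ with a single output, so it is small, while $\beta$ keeps an input. If $\nu=2$, then $\beta$ is not a ladder, and the merged tensor has a single output. By (N1), its norm is unchanged if we take instead one outer leg of $\alpha$ as the only input. In that channel $\alpha$ is small and $\beta$ is bounded.
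\end{proof}

\section{The number of skeletons of given degree}\label{sec:count}

In a skeleton $\cG$, choose a maximal family of disjoint rungs among the vertices that carry no external leg. Two of these rungs share at most two edges. Call them linked if they share two vertex-disjoint edges. Each rung has at most two links, and a cycle of links would be a vacuum component. The links therefore arrange the rungs into maximal ladders.

Contracting each of these ladders to a four-valent vertex gives the \emph{reduced graph} $\Gamma$. We keep the type of each vertex and an ordering of its half-edges, so that $\cG$ is determined by $\Gamma$ and the lengths of the ladders. Let $v$ be the number of vertices of $\Gamma$.

\begin{proposition}\label{prop:count}
Fix the number $j\geq2$ of legs.
\begin{enumerate}
\item[(a)] Every skeleton has $\omega\geq0$. Every two-point skeleton other than the melon has $\omega\geq1/2$.
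\item[(b)] A skeleton of degree $\omega$ has $v\leq C(1+\omega)$.
\item[(c)] At most $C^v\,v^{2\omega/r}$ reduced graphs with $v$ vertices come from skeletons of degree $\omega$.
\end{enumerate}
\end{proposition}

\subsection{Blocks, and proof of (a)}

Attach all legs of $\Gamma$ to a new root vertex $o$. The resulting graph has no bridge, and $o$ is not a cut vertex. Decompose it into blocks, each loop being a block. The \emph{top} of a block is its vertex nearest to $o$. A vertex other than $o$ is \emph{dressed} if it is the top of a block. Let $k$ be the number of dressed vertices. A ladder is never dressed: together with the part hanging from it, it would form a set left by at most two edges.

A block $\cB$, with everything below it, defines an invariant tensor $X_\cB$ on its half-edges at the top. For a loop, $X_\cB=\bP$. Let $\bar X_\cB$ be $X_\cB$ rescaled to norm $\sqrt n$. If $\cB$ is not a loop, turn it into a closed network as follows. Put $\bar X_\cB$ at the top. At any other vertex $u$, put the tensor of $u$ contracted with the $\bar X_{\cB'}$ of the blocks with top $u$. Write the value of this network as $\asymp N^{r-\omega_\cB}$. Undoing the rescalings gives
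\begin{equation}\label{eq:blocks}
\omega(\cG)=\sum_\cB\omega_\cB .
\end{equation}

Order $\cB$ bipolarly from its top and apply \eqref{eq:product}. The first vertex gives $\sqrt n$. By (N1), the last gives $\sqrt n$ times its norm in a single-leg channel. By Lemmas~\ref{lem:vertex} and~\ref{lem:ladder}, all channel norms are bounded, and those of dressed vertices are small. Hence
\begin{equation}\label{eq:k}
\omega\geq k/2 .
\end{equation}

It remains to treat a non-melonic skeleton with $j=2$ and $k=0$. Joining the two legs of $\cG$ gives a vacuum graph of value $nf(\cG)$. It has at least three vertices, no loop, no cut vertex, and no cut with fewer than three edges.

If it contains a rung, contract that rung. The new vertex is not a cut vertex, as it has only four edges. Its Euclidean norm is $O(\sqrt{n/N})$, so a bipolar ordering starting there gives $\omega\geq1/2$. If it contains no rung, any two vertices share at most $q-3$ edges. We then order $\cG$ bipolarly from one leg to the other and apply Lemma~\ref{lem:pair} to the set of all vertices. This proves (a).

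\subsection{Proof of (b)}

Place $\cA(\cG)$, rescaled to norm $\sqrt n$, at the root. The closed network on $\Gamma\cup\{o\}$ then has value $\asymp N^{r-\omega}$. Choose a maximal family of vertex-disjoint cycles of lengths $2$, $3$ or $4$ in $\Gamma$, and let $p$ be their number.

\paragraph{Few short cycles.} Expand all vertices by (N2). By (N3) we may take the edges unbroken, so that a face never turns back along an edge. A face of length at most four must then meet the root, a loop, or one of the chosen cycles. At most $C(1+k+p)$ faces meet these. Every other face uses at least five corners. A vertex of valence $d\geq4$ has $rd/2$ corners, so it contributes at most $rd/10-r(d-2)/4\leq-1/4$ to the exponent. Thus
\begin{equation}\label{eq:v}
\omega\geq v/4-C(1+k+p).
\end{equation}

\paragraph{Many short cycles.} Absorb the loops into their vertices. For each remaining block not containing $o$, add an auxiliary edge from $o$ to one of its vertices other than the top. With these $Ck$ or fewer edges, the graph has no cut vertex. Auxiliary edges serve only to construct orderings and carry no tensor.

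For a chosen cycle $\gamma$, let $\hat\gamma$ be the union of $\gamma$ and of the components of its complement that do not contain $o$. Both $\hat\gamma$ and its complement are connected. Two such sets are nested if one cycle lies in the set of the other, and disjoint otherwise. Let $p_0$ be the number of minimal sets $\hat\gamma$, and apply Lemma~\ref{lem:order} to them.

Call a vertex exceptional if it is first, last, dressed, or joined to $o$ by a true or auxiliary edge. There are at most $C(1+k)$ such vertices, and each contributes at most $N^C$ to \eqref{eq:product}. All others are bounded. By the skeleton condition and the maximality of the rungs and ladders, Lemma~\ref{lem:pair} applies to each minimal $\hat\gamma$ without exceptional vertices. Therefore
\begin{equation}\label{eq:p0}
\omega\geq p_0/2-C(1+k).
\end{equation}

Now add an auxiliary edge from $o$ to each of the $p_0$ cycles with minimal $\hat\gamma$, and recompute the sets $\hat\gamma$. Any component that was cut off by $\gamma$ and contained a chosen cycle also contained a minimal one, so it is now attached to $o$. All $p$ new sets are therefore disjoint, and the same argument gives
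\begin{equation}\label{eq:p}
\omega\geq p/2-C(1+k+p_0).
\end{equation}
Inequalities \eqref{eq:k}, \eqref{eq:p0}, \eqref{eq:p} and \eqref{eq:v} bound $k$, $p_0$, $p$ and $v$, in turn, by $C(1+\omega)$. This proves (b).

\subsection{Proof of (c)}

\paragraph{The cost of a block.} Let $\cB$ be a block other than a loop, with $v_\cB$ vertices including the top, and $E_\cB$ edges. Order it bipolarly from the top. We evaluate its network by adding one vertex $u$ at a time. On adding $u$, we expand its tensor in pairings $\pi_u$, and we expand the projectors on its incoming edges.

At each stage, a term is a pairing of the indices on the open edges. These edges still carry their projectors. We may therefore discard a term as soon as a strand has both ends on the same open edge.

Fix a surviving term. The faces completed on adding $u$ contain certain strands of the part built before $u$. We call these strands the \emph{arcs} of $u$. Each arc joins two \emph{distinct} incoming edges of $u$. The arcs thus group the $a_u$ incoming edges into $c_u\geq1$ connected classes. The classes with at least two edges form a family.

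Apply (N3) to the incoming edges, keeping only the arcs, and then apply Lemma~\ref{lem:faces}. The completed faces and the coefficients of the incoming edges together have exponent at most
\[
\Delta^*_{\pi_u}+\frac r2(a_u-c_u).
\]
An extra $r/2$ is needed at the last vertex, the only one at which the family can cover all legs.

Every vertex other than the top is tame, which cancels the $\Delta^*_{\pi_u}$. What remains of the vertex coefficients, including the top, has total exponent $-\frac r2(E_\cB-v_\cB)$. Since $\sum_ua_u=E_\cB$, the term is
\[
O\big(N^{r-r\kappa/2}\big),\qquad\text{where }\ \kappa=\sum_{u\neq\text{top}}(c_u-1).
\]
So at least one surviving term has $\kappa\leq2\omega_\cB/r$.

\paragraph{Encoding a block.} For such a term we record the following data.
\begin{enumerate}
\item For each class, one of its edges, together with the half-edge at which that edge starts. One such edge per vertex gives a spanning tree rooted at the top, for which there are $C^{v_\cB}$ choices. The tree names the vertices. Each of the other $\kappa$ edges has at most $Cv$ choices.
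\item At each vertex, the pairing $\pi_u$, the incoming legs, and the terms chosen in their projectors. For each arc, the incoming legs and strand positions of its two ends. This gives $C^{v_\cB}$ choices.
\item The length of each arc. Arcs of different vertices lie on different faces, so all arcs are disjoint and their total length is at most $Cv_\cB$. This again gives $C^{v_\cB}$ choices.
\end{enumerate}

These data determine $\cB$, although they do not include the ordering. Indeed, take two blocks with the same data and proceed along the ordering of the first. Suppose that all vertices before $u$ have the same incoming edges in both. In each class of $u$, one edge is the same by item~1. If an arc starts on an edge known to be the same, follow it for its recorded length. In the first block it uses only incoming edges of earlier vertices. It therefore follows the same route in the second block, and ends on the same half-edge. So the edge at its other end is also the same. Classes are connected, which completes the induction.

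As $\kappa\leq Cv_\cB$, there are at most $C^{v_\cB}v^\kappa$ blocks with given $v_\cB$ and $\kappa$. The tree of blocks, their sizes, their values of $\kappa$, the loops and the vertex types can be chosen in $C^v$ ways. By \eqref{eq:blocks}, the values of $\kappa$ add up to at most $2\omega/r$. This proves (c). \qed

\section{Large orders}\label{sec:large}

\subsection{A bound up to order $N^{r/2}$}

The coefficients $c_\pi$ of an amplitude are rational in $x=N^{-1/2}$, and we now let $x$ be complex. Put $a(\cG)=|f(\cG)|$ if $j=2$, and $a(\cG)=\max_\pi|N^{r(j-2)/4}c_\pi|$ if $j\geq3$. For integer $N$, Lemma~\ref{lem:coef} gives $\|\cA(\cG)\|\leq C\sqrt n\,a(\cG)$.

\begin{proposition}\label{prop:sum}
Let $0<\lambda_1<\lambda_c$ and $j\geq2$. There are $\eta,x_0,C>0$ such that, for $0<|x|\leq x_0$, the connected graphs with $j$ legs satisfy
\[
\sum_{\cG:\ V\leq\eta|N|^{r/2}}\frac{\lambda_1^V\,a(\cG)}{|\Aut\cG|}\leq C .
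\]
For $j=2$ one can take $C=4/3$.
\end{proposition}
\begin{proof}
Choose $m'>m$ for which $\lambda_1$ is still subcritical. Let $G'<q/r$ be the corresponding solution of \eqref{eq:G} at $\lambda_1$, and let $y=\lambda_1G'^{\,q/2}$. Then
\begin{equation}\label{eq:y}
m'y^2=G'-1<1/r .
\end{equation}

\emph{Ladders.} For operators from two legs to two legs, use the norm $\sum_\pi|c_\pi||N|^{r-\cut_\pi/2}$, where the cut separates input from output. By \eqref{eq:deltanorm} it is submultiplicative, also for complex $N$. The norm of $L^\ell$ is continuous at $x=0$. By Lemma~\ref{lem:coef} and \eqref{eq:rung}, its value there is at most $C(r!\,m)^\ell$, with $C$ independent of $\ell$. Fix an $\ell$ for which this is less than $(r!\,m')^\ell$, and choose $x_0$ so that the inequality persists for $|x|\leq x_0$. By submultiplicativity, the norm of $L^\ell$ is then at most $C(r!\,m')^\ell$ for all $\ell$. We also take $x_0$ so small that $\bP$ and $1/n$ have no pole in $0<|x|\leq x_0$.

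\emph{Skeletons.} Let $\cG$ be a skeleton whose ladders have $\ell$ rungs in all. Its reduced graph expands into at most $C^v$ terms, each with at most $Cv$ faces. So $a(\cG)\leq C^v(r!\,m')^\ell$ on the circle $|x|=x_0$. The functions defining $a(\cG)$ vanish to order at least $2\omega$ at $x=0$, and the Schwarz lemma gives
\[
a(\cG)\leq C^v(r!\,m')^\ell\,|x/x_0|^{2\omega}\qquad(|x|\leq x_0).
\]
Permuting the edges in each rung shows that $|\Aut\cG|\geq(r-1)!^{\,\ell}$. With a weight $y$ per vertex, each ladder therefore contributes at most $\sum_\ell(rm'y^2)^\ell$, which converges by \eqref{eq:y}. By Proposition~\ref{prop:count}(b,c), the skeletons of degree $\omega$ with $V\leq\eta|N|^{r/2}$ satisfy
\begin{equation}\label{eq:skel}
\sum\frac{y^Va(\cG)}{|\Aut\cG|}\leq\sum_{v\leq C(1+\omega)}C^v\big(\eta|N|^{r/2}\big)^{2\omega/r}|x/x_0|^{2\omega}\leq C\,(C\eta^{2/r})^{\omega}.
\end{equation}
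For small $\eta$ this is summable over $\omega$. By Proposition~\ref{prop:count}(a), the non-melonic two-point skeletons add up to at most $C\eta^{1/r}$. The melon contributes $(m+O(x))y^2$. Choosing first $x_0$ and then $\eta$ small, the total for $j=2$ is at most $m'y^2$.

\emph{Insertions.} We show by induction on $V_1\leq\eta|N|^{r/2}$ that the two-point sum of the proposition, restricted to $V\leq V_1$, is at most $G'$. Inserted graphs have fewer than $V_1$ vertices, and a skeleton has $q/2$ insertion sites per vertex. The sum is therefore at most $1+m'y^2=G'$, as required. Note that $G'\leq4/3$. For $j\geq3$, the sum is at most $G'^{\,j/2}$ times the sum of \eqref{eq:skel} over $\omega$.
\end{proof}

\subsection{Upper bound}

Write $F=\sum_{V\geq1}\lambda^V\varphi_V(x)$.

\begin{proposition}\label{prop:gevrey}
The statements of Theorem~\ref{thm:large} up to and including \eqref{eq:gevrey} hold. Moreover, if $|\lambda|<\lambda_c$ and $\eta'>0$ is small enough, then for all $\omega_0$ and all large integers $N$,
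\begin{equation}\label{eq:remainder}
\Big|\sum_{V\leq\eta'N^{r/2}}\lambda^V\varphi_V(x)-\sum_{\omega<\omega_0}N^{-\omega}F^{(\omega)}(\lambda)\Big|\leq C^{1+\omega_0}\omega_0^{2\omega_0/r}N^{-\omega_0}.
\end{equation}
\end{proposition}
\begin{proof}
Take $|\lambda|<\lambda_1<\lambda_c$. By \eqref{eq:Fg} and Proposition~\ref{prop:sum}, $\varphi_V$ is holomorphic and bounded by $C\lambda_1^{-V}$ on a disc of radius $\xi_V=cV^{-1/r}$. Its Taylor coefficients thus obey $|\varphi_{V,k}|\leq C\lambda_1^{-V}\xi_V^{-k}$. Since
\begin{equation}\label{eq:gamma}
\sum_V|\lambda/\lambda_1|^V\xi_V^{-k}\leq C^{1+k}k^{k/r},
\end{equation}
the series $F^{(\omega)}=\sum_V\lambda^V\varphi_{V,2\omega}$ converges and satisfies \eqref{eq:gevrey}. At $x=0$ the melon is the only two-point skeleton that survives, so $g=G$ there. This gives $F^{(0)}$.

Take $\eta'$ so small that $x\leq\xi_V/2$ for $V\leq\eta'N^{r/2}$. For these $V$, the Taylor remainder of order $k=2\omega_0$ is at most $C\lambda_1^{-V}(x/\xi_V)^k$. For the other $V$ we have $x/\xi_V\geq c$, so the Taylor polynomial itself is at most $C\lambda_1^{-V}(Cx/\xi_V)^k$. Summing with \eqref{eq:gamma} gives \eqref{eq:remainder}.
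\end{proof}

\subsection{Divergence}

\begin{proposition}\label{prop:diverge}
Inequality \eqref{eq:diverge} holds outside a set of zero capacity.
\end{proposition}
\begin{proof}
The functions $u_k=k^{-1}\ln(|F^{(k/2)}|\,k^{-k/r})$ are subharmonic on the disc and locally uniformly bounded above. For such a sequence, either $\limsup u_k>-\infty$ outside a set of zero capacity, or $u_k\to-\infty$ locally uniformly \cite[Theorems~3.4.3 and~3.5.1]{Ransford}. Suppose that the second case holds, and fix $0<\lambda_1<\lambda_c$. By Cauchy's estimate, for every $\varepsilon>0$,
\begin{equation}\label{eq:toogood}
|\varphi_{V,k}|\leq C_\varepsilon\lambda_1^{-V}(\varepsilon k^{1/r})^k .
\end{equation}
Put $s=(r-1)/2$. The total weight of the two-point graphs with $V$ vertices is at most $(qV+1)!!/V!\leq C^VV^{sV}$. Each amplitude is at most $C^V$ on $|x|=x_0$. So we also have
\begin{equation}\label{eq:trivial}
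|\varphi_{V,k}|\leq C^VV^{sV}x_0^{-k}.
\end{equation}

We claim that for every $\delta>0$, all large integers $N$ and all $V\leq N^r$,
\begin{equation}\label{eq:claim}
|\varphi_V(x)|\leq C_\delta V\big(\lambda_1^{-V}+\delta^V(Vx^r)^{sV}\big).
\end{equation}
It suffices to treat large $V$. Split the Taylor series at $k_*=rsV+\Lambda V/\ln V\leq2rsV$, where $\Lambda$ is a constant. Since $x\leq V^{-1/(2r)}$, \eqref{eq:trivial} bounds the terms with $k>k_*$ by $C^Ve^{-\Lambda V/(2r)}(Vx^r)^{sV}$ in total. The function $k\mapsto(\varepsilon k^{1/r}x)^k$ is log-convex. For $k\leq k_*$ and small $\varepsilon$, it is therefore at most
\[
1+(C\varepsilon)^{rsV}e^{\Lambda V/r}(Vx^r)^{sV}.
\]
Using \eqref{eq:toogood}, and choosing $\Lambda$ large and then $\varepsilon$ small, we get \eqref{eq:claim}.

Now let $N$ be even, $M=N^r$ and $t=(2\delta)^{-1}M^{-s/2}$. We have $\ln Z=M\sum_V\lambda^V\varphi_V/(qV)$, and by \eqref{eq:claim},
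\[
\sum_{V\leq M}\frac{t^V|\varphi_V|}{qV}\leq C_\delta\sum_{1\leq V\leq M}\Big((t/\lambda_1)^V+2^{-V}(V/M)^{sV}\Big)\longrightarrow0 .
\]
The coefficient of $\lambda^M$ in $Z$ is thus at most $t^{-M}e^{o(M)}$. This coefficient is the Gaussian moment $\E H^M/M!$. Since $H=M^{-s/2}I$ and $s+1=q/2$, we obtain
\begin{equation}\label{eq:LM}
(\E I^M)^{1/M}\leq3\delta\,M^{q/2}\qquad\text{for large }N.
\end{equation}

On the other hand, fix a unit tensor $\Phi\in\cV$, independent of $N$, with $I(\Phi)\neq0$. The conditional expectation of $I$ given $z=T\cdot\Phi$ is a polynomial in $z$ of degree $q$, with leading coefficient $I(\Phi)$. On at least half of the interval $[\sqrt M,2\sqrt M]$, all its roots are at distance at least $\sqrt M/(4q)$, so its modulus is at least $cM^{q/2}$. That set has Gaussian measure at least $e^{-3M}$. By Jensen's inequality, $(\E I^M)^{1/M}\geq cM^{q/2}$. This contradicts \eqref{eq:LM} for small $\delta$.
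\end{proof}

\section{The melonic vacuum and its decay}\label{sec:vacuum}

Fix a real $\lambda$ and $0<|\lambda|<\lambda_3<\lambda_2<\lambda_1<\lambda_c$. Let $V_*=\eta N^{r/2}$, with $\eta$ given by Proposition~\ref{prop:sum} for $j=2$, and let $K=\lfloor V_*/(4r)\rfloor$. A quantity is \emph{negligible} if it is $O(e^{-cN^{r/2}})$ for some $c>0$.

\subsection{Truncated tree expansion}

Extend $B$ to a two-sided Brownian motion. For $t_0\in\{0,-\infty\}$, define
\[
X^{(0)}_t=\sqrt2\int_{t_0}^te^{s-t}dB_s,\qquad
X^{(k)}_t=\frac1{r!}\sum_{k_1+\dots+k_r=k-1}\int_{t_0}^te^{s-t}\,W\big(X^{(k_1)}_s,\dots,X^{(k_r)}_s,\cdot\big)\,ds .
\]
The process $Y=\sum_{k\leq K}\lambda^kX^{(k)}$ is written $Y^0$ or $Y^\infty$ according to $t_0$. The second one is stationary. Both satisfy
\begin{equation}\label{eq:approx}
dY_t=-\big(\nabla S(Y_t)+R_t\big)dt+\sqrt2\,dB_t ,
\end{equation}
where $R_t$ collects the terms of $\lambda\nabla H(Y_t)$ of orders $K+1,\dots,rK+1$ in $\lambda$.

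The following lemma is a form of the known equivalence between stochastic and Feynman diagrams \cite{PW,GH}. Give the edges and legs of a graph independent exponential lengths of mean one.

\begin{lemma}\label{lem:PW}
Fix a choice of $t_0$ for each of $j$ factors. Then
\[
\E\big[X^{(k_1)}_t\otimes\dots\otimes X^{(k_j)}_t\big]=\sum_{\cG:\,V=\sum k_i}\frac{w_\cG(k_1,\dots,k_j)}{|\Aut\cG|}\,\cA(\cG),
\]
with graphs as in \eqref{eq:feynman} and $w_\cG\geq0$. For each $\cG$, the sum of $w_\cG$ over $(k_1,\dots,k_j)$ lies between $\Prob(\text{total length}\leq t)$ and $1$. It equals $1$ if all factors are stationary. Non-negativity and the upper bound persist if each $X^{(k_i)}_t$ is replaced by the integrand of its last time integral at $s=t$.
\end{lemma}
\begin{proof}
Each $X^{(k)}$ is a sum over rooted trees with $k$ vertices, weighted by inverse symmetry factors. Wick's theorem pairs their leaves. This produces a graph $\cG$, of weight $1/|\Aut\cG|$, with a spanning forest rooted at the legs.

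Take the length $l$ of a forest edge to be the time it spans. A paired edge joins times $s,s'$ through a noise time $u<\min(s,s')$, and we take its length to be $l=s+s'-2u$. In both cases the integration measure is $e^{-l}dl$. In the stationary case the only constraints are $l>|s-s'|$ on paired edges. They say that the forest consists of the shortest paths to the outer ends of the legs. Almost surely exactly one forest has this property, so the weights add up to $1$.

Taking $t_0=0$ adds the constraints that some times be positive. These hold when the total length is less than $t$. The last assertion is the same argument with legs of length zero.
\end{proof}

\begin{lemma}\label{lem:approx}
For $Y=Y^0$ and $Y=Y^\infty$, uniformly in $t\geq0$, we have $\E|Y_t|^2\leq Cn$, while $\E|R_t|^2$ and $\Prob(|Y_t|^2>1.9\,n)$ are negligible. For $t\geq N^{r/2}-1$, $\E|Y^0_t-Y^\infty_t|^2$ is negligible.
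\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:PW} and Proposition~\ref{prop:sum} throughout. They give the first bound directly. The graphs in $\E|R_t|^2$ have $2K<V\leq V_*$, so $\E|R_t|^2\leq Cn|\lambda/\lambda_1|^{2K}$.

A two-point graph has $E=qV/2+1$ edges, legs included. Its weight in $\E|Y^0_t-Y^\infty_t|^2$ is at most $4\,\Prob(\text{total length}>t)$ in modulus, since the constraints in the four terms of the square agree outside that event. This probability is at most $e^{-ut}(1-u)^{-E}$. A small fixed $u>0$ gives the last claim.

For the tail bound, let $M_p$ be the sum of the absolute values of the terms of $\langle|T|^{2p}\rangle$ with $V\leq V_*$, at coupling $\lambda_2$. View each factor $|T|^2$ as an oriented, labeled mark on an edge of a vacuum graph. Cutting a component at its first mark gives a two-point graph. The exponential generating function for placing the other marks on it is $(1-2u)^{-E}$. So, for small $u>0$,
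\[
\sum_p\frac{M_pu^p}{p!}\leq\exp\Big(un\sum_{V\leq V_*}\frac{\lambda_2^V\,|f(\cG)|}{|\Aut\cG|}(1-2u)^{-E}\Big)\leq e^{3un/2}.
\]
Taking $u=2p/(3n)$, we get
\begin{equation}\label{eq:Mp}
M_p\leq e\sqrt p\,(3n/2)^p\qquad(1\leq p\leq V_*).
\end{equation}

For $1\leq k\leq K$, take $p=\lfloor V_*/(2k)\rfloor$, so that $V_*/2\leq2kp\leq V_*$. Since $\lambda_2^{2kp}\,\E|X^{(k)}_t|^{2p}\leq M_p$, the event $|X^{(k)}_t|>\sqrt{2n}\,\lambda_3^{-k}$ has negligible probability, uniformly in $k$. Fix $k_0\geq1$ with $\sum_{k>k_0}|\lambda/\lambda_3|^k\leq0.01$. Outside these events, the terms with $k>k_0$ have total norm at most $0.01\sqrt{2n}$. By \eqref{eq:Mp} with $p=\lfloor V_*/(2k_0)\rfloor$, the sum of the other terms has squared norm above $1.7\,n$ with negligible probability. Finally, $(\sqrt{1.7}+0.01\sqrt2)^2<1.9$.
\end{proof}

\subsection{The state reached by the dynamics}

\begin{proposition}\label{prop:state}
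There is an invariant open set $\Omega\subset\ball$ for which Theorem~\ref{thm:vacuum}(i) holds. The measure $\mu$ is at negligible total variation distance from the law of $Y^\infty_0$.
\end{proposition}
\begin{proof}
\emph{Comparison of the processes.} Let $N^{r/2}\leq t\leq e^{cN^{r/2}}$. We take $c$ so small that the negligible quantities below remain negligible after multiplication by $t$.

Let $\chi$ be a smooth non-decreasing function, equal to $0$ below $1.9$ and to $1$ above $2$. By It\^o's formula for $\chi(|Y_s|^2/n)$, the probability that $Y$ is outside $\ball$ at some time in $[0,t]$ is at most
\[
\Prob(|Y_0|^2>1.9\,n)+N^C\int_0^t\big(\Prob(|Y_s|^2>1.9\,n)+\E|R_s|\big)ds .
\]
This is negligible.

Put $\hat Y=(1-\theta)Y^0+\theta Y^\infty$, where $\theta$ vanishes until time $t-1$ and rises linearly to $1$ at time $t$. Then $\hat Y_0=0$, $\hat Y_t=Y^\infty_t$, and $\hat Y$ satisfies \eqref{eq:approx} with an adapted remainder $\hat R$. On $\ball$, the map $\nabla S$ is $N^C$-Lipschitz. So, as long as $Y^0$ and $Y^\infty$ are in $\ball$,
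\[
|\hat R_s|\leq|R^0_s|+|R^\infty_s|+N^C|Y^0_s-Y^\infty_s|\,\mathbf 1_{s\geq t-1}.
\]
Stop when $Y^0$ or $Y^\infty$ leaves $\ball$, or when $\int|\hat R|^2ds$ reaches a threshold $\varepsilon$. By Lemma~\ref{lem:approx} and Markov's inequality, we can choose $\varepsilon$ negligible so that stopping before $t$ has negligible probability.

By Girsanov's theorem and Pinsker's inequality, there is a probability measure within total variation $\sqrt\varepsilon$ under which $\hat Y$ solves \eqref{eq:langevin} until it is stopped. The solution of \eqref{eq:langevin} is unique up to $\tau$. Hence $\Prob(\tau\leq t)$ is negligible, and so is the distance between the laws of $T_{t\wedge\tau}$ and $Y^\infty_0$.

\emph{Identification of the law.} We use an argument of Bogachev and R\"ockner \cite{BR}. Let $Y=Y_0^\infty$ and $Y'=Y+\sigma\zeta$, with $\zeta$ an independent standard Gaussian. The density $\varrho$ of $Y'$ is smooth, positive and invariant. The function $\psi=\ln\varrho+S$ and its gradient have polynomial growth, and $Y$ has moments of all orders. Stationarity and \eqref{eq:approx} give
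\[
\E\big[\Delta\phi(Y)-(\nabla S(Y)+R_0)\cdot\nabla\phi(Y)\big]=0\qquad\text{for }\phi(y)=\E\,\psi(y+\sigma\zeta).
\]
Gaussian integration by parts turns the first term into $-\E[(\nabla\psi\cdot\nabla\ln\varrho)(Y')]$. Therefore
\[
\E|\nabla\psi(Y')|^2=\E\big[\nabla\psi(Y')\cdot\big(\nabla S(Y')-\nabla S(Y)-R_0\big)\big].
\]
If $\sigma=\sigma(N)$ is small enough, Cauchy--Schwarz shows that $\E|\nabla\psi(Y')|^2$ is negligible. By the first step, the law of $Y$ is negligibly close to an absolutely continuous measure. So, for small $\sigma$, the laws of $Y$ and $Y'$ are negligibly close as well.

The variable $Y'$ is a polynomial of degree at most $rK+1$ in Gaussian variables. Its Malliavin derivative thus satisfies $\E\|DY'\|^2\leq(rK+1)\,\E|Y'|^2\leq N^C$. We apply the Gaussian inequality $\E|U-\E U|\leq\frac\pi2\E\|DU\|$ \cite{Pisier} to $U=\psi(Y')$. It gives $\E|U-\E U|\leq\varepsilon'$ for a negligible $\varepsilon'>0$. Set
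\[
\Omega=\big\{T\in\ball:\ |\psi(T)-\E U|<\sqrt{\varepsilon'}\big\}.
\]
Then $\Prob(Y'\notin\Omega)$ is negligible. On $\Omega$, the density $\varrho$ is a constant multiple of $e^{-S}$ up to a factor $1+O(\sqrt{\varepsilon'})$. The law of $Y'$ is thus negligibly close to $\mu$.
\end{proof}

\begin{proposition}\label{prop:moments}
For each $j$ and each small enough $\eta'>0$, the moment $\E_\mu T^{\otimes j}$ differs negligibly from the sum \eqref{eq:feynman} restricted to $V\leq\eta'N^{r/2}$. Theorem~\ref{thm:vacuum}(ii) holds.
\end{proposition}
\begin{proof}
Let $K'=\lfloor\eta'N^{r/2}\rfloor\leq K$, and let $\tilde Y$ be $Y^\infty_0$ truncated at order $K'$. Then $\E|Y^\infty_0-\tilde Y|^2$ is negligible, and $\E|\tilde Y|^{2j}\leq N^C$ by \eqref{eq:Mp}. Since $\mu$ is supported in $\ball$, Proposition~\ref{prop:state} shows that $\E_\mu T^{\otimes j}-\E\tilde Y^{\otimes j}$ is negligible.

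By Lemma~\ref{lem:PW}, $\E\tilde Y^{\otimes j}$ contains the graphs with $V\leq K'$ with weight $1$, and those with $K'<V\leq jK'$ with weights in $[0,1]$. The latter have a negligible sum, by Proposition~\ref{prop:sum} applied to each component. This proves the first claim.

For $j=q$, it follows that $qN^{-r}\lambda\,\E_\mu H$ is negligibly close to the first sum in \eqref{eq:remainder}. As $e^{-cN^{r/2}}\leq C^{1+\omega_0}\omega_0^{2\omega_0/r}N^{-\omega_0}$ for all $\omega_0$, we obtain (ii).
\end{proof}

\subsection{Decay}

By Theorem~\ref{thm:vacuum}(ii), $\lambda\E_\mu H>0$ for one large value of $N$. So there is a unit tensor $\Phi$ with $\lambda I(\Phi)>0$. We keep it fixed as $N$ grows.

\begin{lemma}\label{lem:barrier}
With $\mu$-probability tending to one, $\sup_{s\geq0}S(T+s\Phi)\leq S(T)+CN^{r/2}$.
\end{lemma}
\begin{proof}
For $d+J=q$, let $W_d=W(\Phi^{\otimes d}\otimes T^{\otimes J})$. We claim that
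\begin{equation}\label{eq:Wd}
\E_\mu W_d^2=o\big(N^{-r(d-2)/2}\big)\qquad(1\leq d\leq r).
\end{equation}

For $d=1$, Schur's lemma gives $\E_\mu W_1^2=r!^2\,\E_\mu|\nabla H|^2/n$. The expansion of $\lambda^2\langle|\nabla H|^2\rangle$ is the sum of the traces of the two-point graphs whose legs lie on distinct vertices. So $\E_\mu W_1^2=O(1)$, by Propositions~\ref{prop:sum} and~\ref{prop:moments}.

Let $d\geq2$, so that $1\leq J<r$. Then $W_d$ is $N^{-r(r-1)/4}$ times a fixed finite combination of terms. In each term, $J$ copies of $T$ are contracted along the edges of a complete graph $K_J$, and all other indices are fixed. By the same two propositions, $\E_\mu T^{\otimes2J}$ is, up to a negligible error, a finite sum of products of invariant tensors of orders $j_i\geq2$ and norms $O(\sqrt n)$. Their coefficients are $O(N^{-r(j_i-2)/4})$.

The two copies of $K_J$ in $W_d^2$ have $J(J-1)$ edges. A face uses at least two of them, unless it uses a single edge with both ends on one invariant tensor. The $i$-th tensor has at most $j_i(\min(j_i,J)-1)/2$ such edges. The exponent of $N$ in $\E_\mu W_d^2$ is therefore at most
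\[
-\frac{r(r-1)}2+\frac{J(J-1)}2+\frac14\sum_i\Big[j_i\big(\min(j_i,J)-1\big)-r(j_i-2)\Big].
\]
Each bracket is at most $j_i$, because $j(\min(j,J)-2)\leq J(j-2)$ for $j\geq2$. Since $\sum j_i=2J$, the exponent is at most $-r(d-2)/2-J(r-J)/2$. This proves \eqref{eq:Wd}.

Also $\E_\mu(T\cdot\Phi)^2\leq2$, by Schur's lemma. By Chebyshev's inequality, with probability tending to one we have, for all $z\geq0$,
\[
S(T+zN^{r/4}\Phi)-S(T)\leq N^{r/2}\Big(\frac{z^2}2-\lambda I(\Phi)z^q+\sum_{d=1}^rz^d\Big).
\]
The polynomial on the right is bounded above.
\end{proof}

\begin{proposition}\label{prop:decay}
Theorem~\ref{thm:vacuum}(iii) holds.
\end{proposition}
\begin{proof}
Let $h_t(T)$ be the probability that the dynamics started from $T$ stays in $\ball$ until time $t$ and is then in $\Omega$. The generator with Dirichlet conditions on $\ball$ is self-adjoint in $L^2(e^{-S})$. So $h_t\in H^1_0(\ball)$, and the spectral theorem gives
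\[
\int|\nabla h_t|^2e^{-S}\leq\frac1t\int_\Omega e^{-S}.
\]
Extend $h_t$ by zero. The ball has diameter less than $3\sqrt n$, so for almost every $T\in\ball$,
\[
h_t(T)^2\leq3\sqrt n\int_0^{3\sqrt n}|\nabla h_t(T+s\Phi)|^2\,ds .
\]
Let $\Omega'\subset\Omega$ be the event of Lemma~\ref{lem:barrier}. On it, $e^{-S(T)}\leq e^{CN^{r/2}}e^{-S(T+s\Phi)}$. Integrating and translating, we find
\[
\int_{\Omega'}h_t^2\,d\mu\leq9n\,e^{CN^{r/2}}/t .
\]
Since $\mu(\Omega')\to1$, it follows that $\E_\mu h_t\to0$ uniformly in $t\geq e^{2CN^{r/2}}$. The Markov property at time $N^{r/2}$ and part (i) complete the proof.
\end{proof}

\section{Further comments and outlook}\label{sec:outlook}

The exponent $2/r$ in Theorem~\ref{thm:large} and the exponent $r/2$ in the lifetime are optimal. The range of couplings cannot be enlarged to a bigger disc or open interval, since the leading term is singular at $\pm\lambda_c$.

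We have not determined the constant in front of $N^{r/2}$. Lemma~\ref{lem:barrier} suggests an instanton of the potential $|\Phi|^2/(2G)-\lambda I(\Phi)$, in which the bulk of the tensor only dresses the propagator. This is a heuristic. Nor do we know whether $\lambda=0$ is the only exceptional coupling in \eqref{eq:diverge}, or what happens at $\lambda=\pm\lambda_c$.

The set $\Omega$ is selected by the dynamics and is not given by explicit inequalities. Some selection is needed, because $S$ takes values of order $-N^{r(r+3)/4}$ inside $\ball$, for instance at $\sqrt n\,\Phi$. At imaginary coupling the integral over all of $\cV$ converges without any restriction. Our probabilistic argument does not apply to that oscillatory integral.

\end{document}
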